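\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{KPZ scaling for integrable flows on spaces of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time motion of a random equilateral polygon in $\R^3$ under integrable discretizations of the vortex filament flow. The edges form a classical Heisenberg spin chain at infinite temperature. The displacement of a vertex is the integrated spin current, which has been conjectured to fluctuate with the Kardar--Parisi--Zhang exponents. We prove that these exponents are correct: in time $t$ a vertex moves a distance of order $t^{1/3}$, and the motion has a nontrivial scaling limit on windows of $t^{2/3}$ edges. For the discrete-time chain of Krajnik and Prosen all moments converge, so the variance of the current is asymptotic to a positive multiple of $t^{2/3}$. The Hamiltonian chain of Ishimori has the same limit in finite-dimensional distributions. The limit is shown to be a deterministic, self-similar, measure-preserving flow on the space of Brownian curves. The proofs use quaternionic frames and a maximum principle in the spectral parameter.
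\end{abstract}

\maketitle

\section{Introduction}

A polygon in $\R^3$ with unit edges is a sequence of points on the 2-sphere, and so spaces of polygons are symplectic. Kapovich and Millson show in \cite{KM} that bending a closed polygon along a diagonal is a Hamiltonian flow, and Millson and Zombro construct the corresponding K\"ahler structure for smooth loops in \cite{MZ}. Hausmann and Knutson \cite{HK} recover polygon space from quaternionic coordinates, and Needham \cite{N} does the same for smooth loops by passing through framed curves. Needham also shows that a total twist functional generates the motion of the basepoint. That motion is the first in a hierarchy of commuting flows \cite{LP}. The second, generated by the bending energy, is the vortex filament flow $\dot\gamma=\gamma'\times\gamma''$. Symplectic volume is the standard model of a random polygon \cite{CS}, and it is preserved by the integrable polygonal versions of this flow. In this paper we determine the scale on which a random polygon moves under them.

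The problem is well known in statistical mechanics. The edges are the spins of an integrable Heisenberg chain, symplectic volume is the infinite temperature state, and the displacement of a vertex is the total spin which has crossed a bond. Ballistic transport would make this displacement of order $t^{1/2}$, and diffusion would make it of order $t^{1/4}$. Simulations of classical \cite{PZ,DKSD,KP} and quantum \cite{LZP} chains, as well as experiments \cite{Wei}, indicate instead that it is of order $t^{1/3}$, with correlations spreading over $t^{2/3}$ sites. These are the exponents of the Kardar--Parisi--Zhang (KPZ) class of stochastic growth models. They have been explained heuristically by the motion of very large solitons \cite{GV,DGIV}; see \cite{BGI} for a survey. Conserved charges give lower bounds on transport \cite{IDMP,Doyon}, and equilibrium dynamics at positive inverse temperature are constructed in \cite{AKV}, but we know of no proof of the exponents for any of these chains. The nature of the limit has also been debated, since two-point statistics agree numerically with those of the KPZ class while higher ones do not \cite{KSIP,Tak}.

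Our main result establishes the exponents and the existence of the limit. Let $\gamma_n(s)$ be the $n$th vertex of a random polygon after $s$ steps of the integrable map of Krajnik and Prosen \cite{KP} with parameter $\alpha>0$. We show that
$$
N^{-1/3}\Big(\gamma_{\lfloor N^{2/3}x\rfloor}\big(\lfloor Nt/2\alpha\rfloor\big)-\gamma_0(0)\Big)\longrightarrow\Gamma(x,t)
$$
in law and with all moments, where the random field $\Gamma$ does not depend on $\alpha$ (Theorem \ref{thm:limit}) and is not constant in time (Theorem \ref{thm:nontrivial}). In particular,
$$
\E|\gamma_0(s)-\gamma_0(0)|^2\sim c_*(2\alpha s)^{2/3},\qquad 0<c_*<\infty,
$$
and the spin correlation function has a scaling form with dynamical exponent $3/2$ (Corollary \ref{cor:transport}). The continuous-time chain of Ishimori \cite{Ish} has the same limit (Theorem \ref{thm:ishimori}). We also show that $\Gamma$ is a function of the Brownian curve $\Gamma(\cdot,0)$ (Theorem \ref{thm:deterministic}). In this respect it differs from the KPZ fixed point \cite{MQR}, which remains random when its initial condition is given. We do not compute the law of $\Gamma$, or decide whether its two-point function is that of Pr\"ahofer and Spohn \cite{PS}. Finite temperatures and quantum chains are not treated.

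The proof places the polygon in a higher-dimensional lattice of polygons, whose edges are quaternions with real part $\alpha$ and imaginary part of length $\beta$. The lattice carries a frame which depends holomorphically on a parameter $z$. Its mean growth along an edge is
$$
\tfrac43(\im z)^2\big(\beta^2-4\alpha\beta^2\re z+\cdots\big).
$$
We regard $\beta^2$ as an increment of space and $-\alpha\beta^2$ as an increment of time. A maximum principle shows that two lattice points are close in $\R^3$ if the mean growth between them vanishes to high enough order at $z=0$. Doubling every edge multiplies space by $4$ and time by $8$. Thus $8s$ steps of a flow are well approximated by $s$ steps of the same flow at twice the scale, and this is the origin of the exponents.

Several ingredients come from earlier work. Refactorization of quaternionic polynomials underlies Adler's recutting \cite{Adler} and the discrete smoke ring flows of \cite{Hof,PSW}, and is an example of a Yang--Baxter map \cite{Ves}. The independence of edges along lattice paths is an analogue of the Burke property used in \cite{BCS}; see \cite{CrS} for other integrable lattices. Comparing a flow with one that commutes with it is the method of Killip and Vi\c{s}an \cite{KV}, and subharmonicity is a classical tool for transfer matrices \cite{CraigSimon}. The closest rigorous work on long-time behavior that we know is Aggarwal's analysis of soliton velocities in the Toda lattice \cite{Agg}. Our maximum principle takes the place of his scattering relation.

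Section \ref{sec:nets} defines the flow and the lattice, and Section \ref{sec:frames} studies the growth of frames. The maximum principle is proved in Section \ref{sec:rigidity} and applied to the scaling limit in Section \ref{sec:limit}. Section \ref{sec:continuous} deals with continuous time.

\subsection{Notation}

We regard quaternions as complex $2\times2$ matrices in the usual way, so that the unit quaternions form $\mathrm{SU}(2)$ and the imaginary quaternions form $\mathfrak{su}(2)=\R^3$. The imaginary part of $q$ is $\vec q$, and $uv=-\langle u,v\rangle+u\times v$ for $u,v\in\R^3$. Complex numbers act as scalar matrices and commute with quaternions. We always write $y=\im z$. Matrices carry the operator norm $\|\cdot\|$.

For $w=\alpha+i\beta$ with $\beta>0$, let $\bbS_w=\{\alpha+\beta u\mid u\in\bbS^2\}$. Its elements are normal matrices with eigenvalues $w$ and $\overline w$. Each is determined by its $w$-eigenline, taken in rows or in columns; this is the Hopf identification of $\bbS^2$ with $\C P^1$. We call $w$ a \emph{parameter} and put $w^*=-\overline w$. Constants $C$ may change from line to line.

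\section{Polygon Flows and Quaternionic Nets}\label{sec:nets}

\subsection{The Discrete Filament Flow}

A \emph{polygon} is a sequence $(\gamma_n)_{n\in\Z}$ in $\R^3$ whose edges $S_n=\gamma_{n+1}-\gamma_n$ lie in $\bbS^2$. It is \emph{in equilibrium} if the edges are independent and uniformly distributed.

\begin{definition}
Fix $\alpha>0$. The \emph{move at the vertex $n$} replaces $(S,S')=(S_{n-1},S_n)$ by
\begin{equation}\label{eqn:move}
\left(\frac{cS+\alpha^2S'+\alpha\, S\times S'}{c+\alpha^2},\ \frac{cS'+\alpha^2S-\alpha\, S\times S'}{c+\alpha^2}\right),\qquad c=\frac{1+\langle S,S'\rangle}{2},
\end{equation}
and fixes all vertices other than $\gamma_n$. One step of the \emph{discrete filament flow} applies the move at every odd vertex and then at every even vertex. The polygon after $s\in\Z$ steps is denoted $\gamma_n(s)$.
\end{definition}

This is the model of \cite{KP}. The move rotates $\gamma_n$ about the diagonal joining its neighbors, through an angle determined by the length of the diagonal. It is therefore invertible, and is a bending in the sense of \cite{KM}.

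\subsection{Refactorization}

\begin{lem}\label{lem:unique}
Let $q_k\in\bbS_{w_k}$, with $w_1,\dots,w_m$ distinct. The polynomial $P(z)=(1+zq_1)\cdots(1+zq_m)$ and the list $w_1,\dots,w_m$ determine $q_1,\dots,q_m$.
\end{lem}

\begin{proof}
At $z=-1/w_m$ every factor but the last is invertible. The kernel of $P(-1/w_m)$ is thus the $w_m$-eigenline of $q_m$, which determines $q_m$. Cancel the last factor and repeat.
\end{proof}

\begin{lem}\label{lem:flip}
Let $w\neq w'$ and $(p,q)\in\bbS_w\times\bbS_{w'}$.
\begin{itemize}
\item[(i)] There is a unique $(q',p')\in\bbS_{w'}\times\bbS_w$ with $(1+zp)(1+zq)=(1+zq')(1+zp')$. We call it the \emph{flip} of $(p,q)$.
\item[(ii)] If $p$ and $q$ are independent and uniform, then so are $q'$ and $p'$.
\item[(iii)] For $w=\alpha+i$ and $w'=w^*$, the flip acts on imaginary parts by \eqref{eqn:move}.
\end{itemize}
\end{lem}

\begin{proof}
Let $\eta=\overline p-q=\re(w-w')-(\vec p+\vec q\,)$, which is nonzero, and put $p'=\eta^{-1}p\eta$ and $q'=\eta^{-1}q\eta$. Then $p'+q'=p+q$ because $\eta$ commutes with $p+q$. Also $qp\eta=|p|^2q-qpq=\eta pq$, so $q'p'=pq$. With Lemma \ref{lem:unique} this proves (i).

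Given $\vec p+\vec q$, the law of $(p,q)$ is invariant under rotations about this vector. Conjugation by $\eta$ is such a rotation, and it depends only on the vector. This proves (ii).

For (iii), write $\Sigma=S+S'$ and $\Delta=S-S'$, so that $\eta=2\alpha-\Sigma$. Since $\Sigma\Delta=-\Delta\Sigma=-2S\times S'$ and $|\Sigma|^2=4c$,
$$
\eta^{-1}\Delta\eta=\frac{\overline\eta^{\,2}\Delta}{|\eta|^2}=\frac{(\alpha^2-c)\Delta-2\alpha\,S\times S'}{\alpha^2+c}.
$$
The new edges $\frac12(\Sigma\mp\eta^{-1}\Delta\eta)$ are those in \eqref{eqn:move}.
\end{proof}

\subsection{Stationary Nets}

Let $\W$ be a finite or countable set of parameters, and let $\Lambda=\bigoplus_{w\in\W}\Z e_w$. A path in $\Lambda$ is \emph{increasing} if each of its steps is one of the vectors $+e_w$.

\begin{definition}
A \emph{net} assigns a quaternion $q_w(a)\in\bbS_w$ to each edge $(a,a+e_w)$ of $\Lambda$ in such a way that, for $w\ne w'$,
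\begin{equation}\label{eqn:net}
(1+zq_w(a))(1+zq_{w'}(a+e_w))=(1+zq_{w'}(a))(1+zq_w(a+e_{w'})).
\end{equation}
Its \emph{vertex map} $\gamma:\Lambda\to\R^3$ is given by $\gamma(0)=0$ and $\gamma(a+e_w)-\gamma(a)=\vec q_w(a)$.
\end{definition}

The linear terms of \eqref{eqn:net} show that $\gamma$ is well-defined.

\begin{prop}\label{prop:net}
There is a random net, unique in law, whose labels along every increasing path are independent and uniform.
\end{prop}

\begin{proof}
Consider a finite box in $\Lambda$ and its labeled increasing paths from the lowest corner to the highest. Let $\sigma_k$ flip steps $k$ and $k+1$ if their directions differ, and do nothing otherwise. These maps are involutions, and distant ones commute. The relation $\sigma_k\sigma_{k+1}\sigma_k=\sigma_{k+1}\sigma_k\sigma_{k+1}$ follows from Lemma \ref{lem:unique} when the three directions are distinct, and is immediate otherwise. We obtain an action of a symmetric group.

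Label a path whose steps are sorted by direction. The stabilizer of the underlying path is generated by maps $\sigma_k$ which leave the labels unchanged, so every path receives a well-defined labeling. Two paths through a common edge are related by flips which avoid that edge, so they give it the same label. Hence the labeling extends uniquely to a net on the box.

If the first path has independent uniform labels, then every path does, by Lemma \ref{lem:flip}. The resulting laws are consistent under inclusion of boxes, and Kolmogorov's extension theorem applies.
\end{proof}

We call this the \emph{stationary net} with parameters $\W$. By uniqueness, its law is invariant under translations of $\Lambda$ and rotations of $\R^3$, and its restriction to a subset of the directions is again a stationary net. Multiplying all labels by $\eps>0$ gives the stationary net with parameters $\eps\W$.

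Take $w=\alpha+i$ and $a=m(e_w+e_{w^*})+s(e_{w^*}-e_w)$. By Lemma \ref{lem:flip}(iii),
\begin{equation}\label{eqn:staircase}
\gamma_{2m}(s)=\gamma(a),\qquad\gamma_{2m+1}(s)=\gamma(a+e_w)
\end{equation}
is the discrete filament flow of a polygon in equilibrium. The polygon at each time is an increasing staircase, but the time direction $e_{w^*}-e_w$ is not increasing.

\section{Complexified Frames}\label{sec:frames}

\subsection{The Frame of a Net}

For $q\in\bbS_w$, $w=\alpha+i\beta$ and $|zw|<1$, let
\begin{equation}\label{eqn:L}
L(q;z)=\frac{1+zq}{\sqrt{(1+zw)(1+z\overline w)}}=1+z\vec q-z^2\big(\tfrac12\beta^2+\alpha\vec q\,\big)+O(|zw|^3).
\end{equation}
Let $T(a,b;z)$ be the product of these matrices from left to right along a path from $a$ to $b$, with inverses on edges traversed backwards. We only use directions with $|zw|<1$, and by \eqref{eqn:net} the product does not depend on the path. It is holomorphic in $z$ with values in $\mathrm{SL}(2,\C)$, it lies in $\mathrm{SU}(2)$ for real $z$, and
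\begin{equation}\label{eqn:sym}
T(a,b;z)=1+z\big(\gamma(b)-\gamma(a)\big)+O(z^2).
\end{equation}
We measure its size by
$$
d(a,b;z)=\log\|T(a,b;z)\|^2.
$$
Since $\|T^{-1}\|=\|T\|$ in $\mathrm{SL}(2,\C)$, this is a pseudometric for each $z$. As a function of $z$ it is continuous and subharmonic, and it vanishes on the real axis. It is invariant under $z\mapsto\overline z$, because the adjoint of $T(a,b;\overline z)$ is $T(a,b;z)^{-1}$.

For $y>0$ define
$$
\ell_w(z)=\log\left|\frac{1+z\overline w}{1+zw}\right|>0,\qquad g_w(z)=G(\ell_w(z)),\qquad G(\ell)=\ell\coth\ell-1.
$$

\begin{lem}\label{lem:step}
Let $\phi\in\C^2$ be a unit row vector and let $q$ be uniform in $\bbS_w$. Then $|\phi L(q;z)^{\pm1}|^2$ is uniform on $[e^{-\ell_w},e^{\ell_w}]$, and its logarithm has mean $g_w$. For fixed $w$ and $z\to0$ we have $\ell_w\asymp y$, $g_w\asymp y^2$, and
\begin{align}
g_w+g_{w^*}&=\tfrac83\beta^2y^2+O(|z|^2y^2),\label{eqn:even}\\
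g_{w^*}-g_w&=\tfrac{32}3\alpha\beta^2y^2\re z+O(|z|^3y^2).\label{eqn:odd}
\end{align}
\end{lem}

\begin{proof}
The matrix $L$ is normal, its squared singular values are $e^{\pm\ell_w}$, and its eigenlines are uniformly distributed. The squared length of the projection of $\phi$ to a uniform line is uniform on $[0,1]$. This gives the law, and integration gives the mean.

Expanding the logarithm,
$$
\ell_w=2\sum_{k\geq1}\frac{(-1)^{k+1}}k\im(z^k)\im(w^k)=2\beta y\big(1-2\alpha\re z+O(|z|^2)\big).
$$
The function $G(\ell)=\ell^2/3+O(\ell^4)$ is even. Hence $g_w/y^2$ extends real-analytically to a neighborhood of $0$, is even in $y$, and equals $\frac43\beta^2(1-4\alpha\re z+O(|z|^2))$. Since $g_{w^*}(z)=g_w(-\overline z)$, the two formulas follow by taking the even and odd parts in $\re z$.
\end{proof}

\subsection{Height Functions}

The next lemma says that, for each nonreal $z$, the pseudometric $d$ is close to the distance between points on a line. Let $\W$ be finite and fix $w_0\in\W$.

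\begin{lem}\label{lem:height}
Let $y>0$ and $|zw|<1$ for all $w\in\W$. There are random functions $h$ and $U$ on $\Lambda$, depending measurably on $z$ and on the stationary net, with the following properties.
\begin{itemize}
\item[(i)] For $j\geq1$, $h(a+je_w)-h(a)$ is a sum of $j$ independent variables, each with mean $g_w$ and absolute value at most $\ell_w$.
\item[(ii)] Each $U(a)$ is uniform on $[0,1]$.
\item[(iii)] Almost surely, for all $a$ and $b$,
$$
0\leq d(a,b;z)-|h(b)-h(a)|\leq\log\frac4{U(a)U(b)}.
$$
\end{itemize}
\end{lem}

\begin{proof}
Call a field of row vectors \emph{parallel} if $\psi(b)=\psi(a)T(a,b;z)$ for all $a,b$. By Lemma \ref{lem:step}, the products along the rays in the directions $\pm e_{w_0}$ have positive Lyapunov exponent. Oseledets' theorem \cite{Viana} says that a product of bounded, independent, identically distributed matrices in $\mathrm{SL}(2,\C)$ with positive exponent almost surely contracts exactly one line, and does so exponentially. Thus there are nonzero parallel fields $\psi^\pm$, unique up to scale, such that $\psi^\pm(je_{w_0})$ decays exponentially as $j\to\pm\infty$.

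The matrices $T(je_{w_0},a+je_{w_0};z)$ are bounded in $j$, so $\psi^\pm$ also decay along the rays issuing from any $a$. The line of $\psi^-(a)$ is therefore a function of the labels on the backward ray from $a$, and the line of $\psi^+(a)$ is a function of those on the forward ray. The two lines are independent, and they are uniform by rotation invariance. Put
$$
h(a)=\log\frac{|\psi^-(a)|^2}{|\psi^-(0)|^2},\qquad U(a)=\frac{|\det(\psi^-(a),\psi^+(a))|^2}{|\psi^-(a)|^2|\psi^+(a)|^2}.
$$
Then (ii) holds. The backward ray from $a$ and the segment from $a$ to $a+je_w$ form an increasing path, so (i) follows from Lemma \ref{lem:step}.

Let $D=h(b)-h(a)$ and $T=T(a,b;z)$. The determinant in the definition of $U$ is constant, so $T$ stretches $\psi^-(a)$ by $e^{D/2}$ and $\psi^+(a)$ by $e^{-D/2}\sqrt{U(a)/U(b)}$. The first fact gives $\|T\|=\|T^{-1}\|\geq e^{|D|/2}$. A unit vector has coordinates of size at most $U(a)^{-1/2}$ in the basis $\psi^\pm(a)/|\psi^\pm(a)|$, so $\|T\|\leq2e^{|D|/2}(U(a)U(b))^{-1/2}$.
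\end{proof}

For $b=\sum b_we_w$ we write
$$
\mu(b;z)=\sum_wb_wg_w(z)=\E\big[h(a+b)-h(a)\big].
$$
Call $w=\alpha+i\beta$ \emph{admissible} if $\alpha\neq0$. In this case we define, for $(x,t)\in\R^2$,
$$
b_w(x,t)=\Big\lfloor\frac x{2\beta^2}\Big\rfloor(e_w+e_{w^*})+\Big\lfloor\frac t{2\alpha\beta^2}\Big\rfloor(e_{w^*}-e_w).
$$
By \eqref{eqn:even} and \eqref{eqn:odd}, for small $z$,
\begin{equation}\label{eqn:mean}
\mu(b_w(x,t);z)=\tfrac43y^2\Big(x+4t\re z+O\big(1+|x||z|^2+|t||z|^3\big)\Big).
\end{equation}
The main terms do not depend on $w$.

\section{Rigidity of Stationary Nets}\label{sec:rigidity}

Suppose that $a$ and $b$ are about $N$ steps apart and that $\mu(b-a;z)$ is small. Lemma \ref{lem:height}(i) bounds $D=h(b)-h(a)$ by roughly $\sqrt N\,y$, which only corresponds to a displacement of order $\sqrt N$. The additional information is that $|D-jg_{w_0}|$ is close to the subharmonic function $d(a+je_{w_0},b;\cdot)$ for every integer $j$. We use this to remove the term which is linear in $y$.

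Throughout this section $N$ is large, $H_r=\{|z|<r,\ y>0\}$, and
\begin{equation}\label{eqn:scales}
M=(\log N)^3,\qquad r=N^{-0.12},\qquad A=N^{0.51},\qquad K=N^{0.64}.
\end{equation}
The relevant relations are $Nr^3=K$, $A/(Kr)=N^{-0.01}$ and $\sqrt K=N^{0.32}\ll N^{1/3}$.

\subsection{A Maximum Principle}

The following lemma is deterministic.

\begin{lem}\label{lem:maximum}
Fix $C_0\geq1$. Let $g$ be a $C_0$-Lipschitz function on $H_r$ with $y^2/C_0\leq g\leq C_0y^2$. For integers $|j|\leq N^2$, let $f_j$ be continuous and subharmonic on $\{|z|<r\}$, with $0\leq f_j\leq N^3$. Assume that $f_0(\overline z)=f_0(z)$ and that $f_0$ vanishes on the real axis. Suppose that there are a set $E\subset H_r$ of area at most $e^{-M}$ and a real measurable function $D$ such that, on $H_r\setminus E$,
\begin{align}
\big|f_j-|D-jg|\big|&\leq C_0M\big(1+\sqrt{|j|}\,y\big)\qquad(|j|\leq N^2),\label{eqn:hypa}\\
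|D|&\leq C_0(Ay+Ky^2).\label{eqn:hypb}
\end{align}
If $N$ is large in terms of $C_0$, then
$$
f_0(z)\leq CM^2\sqrt K\,|y|\qquad\text{for }|z|\leq\tfrac12K^{-1/2},
$$
where $C$ depends only on $C_0$.
\end{lem}

\begin{proof}
Call the points of $H_r\setminus E$ \emph{good}. Put $\rho=N^{-4(1+\lceil\log_2N\rceil)}$, and note that $N^3e^{-M}=o(\rho^4)$.

\emph{Step 1.} We show that if $z_0\in H_{r/2}$ is good and $\im z_0\geq1/A$, then
\begin{equation}\label{eqn:osc}
|D(z)-D(z_0)|\leq CM\big(M+\sqrt{|D(z_0)|}\big)\qquad\text{for all good $z$ with }|z-z_0|\leq\rho.
\end{equation}
For $\rho\leq\delta\leq N^{-4}$, let $B_\delta$ be the closed disc of radius $\delta$ about $z_0$, and let $\omega(\delta)$ be the supremum of $|D-D(z_0)|$ over its good points. Let $j$ be the least positive integer with $jg\geq|D(z_0)|+\omega(\delta)$ on $B_\delta$. By \eqref{eqn:hypb}, $j\leq CA^2\leq N^2$. On $B_\delta$ the function $jg$ varies by at most $1$, and $jy^2\leq C(1+|D(z_0)|+\omega(\delta))$. Hence \eqref{eqn:hypa} gives, at good points of $B_\delta$,
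\begin{equation}\label{eqn:local}
f_{\pm j}=jg(z_0)\mp D+O(\xi),\qquad \xi=M\big(1+\sqrt{|D(z_0)|+\omega(\delta)}\big).
\end{equation}
If $z\in B_{\delta N^{-4}}$, the sub-mean inequality and $0\leq f_{\pm j}\leq N^3$ give
$$
f_{\pm j}(z)\leq(1-N^{-4})^{-2}\operatorname*{avg}_{B_\delta}f_{\pm j}\leq\operatorname*{avg}_{B_\delta\setminus E}f_{\pm j}+1.
$$
For good $z$ we substitute \eqref{eqn:local} with both signs, and find that $D(z)$ is within $C\xi$ of the average of $D$ over $B_\delta\setminus E$. This also holds at $z_0$, so
$$
\omega(\delta N^{-4})\leq C\xi\leq\tfrac12\omega(\delta)+CM\big(M+\sqrt{|D(z_0)|}\big).
$$
Since $\omega(N^{-4})\leq N$, iterating $\lceil\log_2N\rceil$ times proves \eqref{eqn:osc}.

\emph{Step 2.} Let $r_k=4^{-k}r$. We show for $0\leq k\leq5$ that
\begin{equation}\label{eqn:induction}
|D|\leq C_k(M^2+Ky^2)+A_ky\qquad\text{at good points of }H_{r_k},
\end{equation}
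where $A_0=C_0A$ and $A_{k+1}=CA_k^2/(Kr)$. The case $k=0$ follows from \eqref{eqn:hypb}.

Assume \eqref{eqn:induction}, and choose a positive integer $j\leq CK$ with $jg\geq(C_k+1)Ky^2$. At good points of $H_{r_k}$, define $\Phi=f_j$ if $D>jg$ and $\Phi=0$ otherwise. Since $A_ky-Ky^2\leq A_k^2/K$,
\begin{equation}\label{eqn:Phi}
\Phi\leq C(M^2+M\sqrt K\,y)+A_k^2/K.
\end{equation}
Let $R=r_k/2$ and
$$
\theta_R(z)=\frac2\pi\arg\frac{R+z}{R-z}.
$$
This function is positive and harmonic in the upper half-plane. It is at least $1$ for $|z|\geq R$, and at most $Cy/R$ for $|z|\leq R/2$. For a large constant $C'$, put
$$
B(z)=C'(M^2+M\sqrt K\,y)+\frac{A_k^2}K\theta_R(z)+1-|z|^2.
$$
We claim that $\Phi\leq B$. For $|z|\geq R$ this follows from \eqref{eqn:Phi}, and for $y\leq1/A$ it follows from \eqref{eqn:hypa} and \eqref{eqn:hypb}.

Suppose that $\sigma=\sup(\Phi-B)>0$, and choose a good point $z_0$ at which $\Phi-B>\max(0,\sigma-\rho^2/4)$. Then $z_0\in H_R$ and $y_0=\im z_0>1/A$. Moreover $\Phi(z_0)>0$, so \eqref{eqn:hypa} gives
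$$
u:=D(z_0)-jg(z_0)\geq\tfrac12C'(M^2+M\sqrt K\,y_0).
$$
By Step 1, at good points within distance $\rho$ of $z_0$ the function $D-jg$ differs from $u$ by at most
$$
CM\big(M+\sqrt u+\sqrt K\,y_0\big)\leq\tfrac12u+C(M^2+M\sqrt K\,y_0).
$$
This is less than $u$ when $C'$ is large. At all these points, therefore, $f_j=\Phi\leq B+\sigma$. The average of $B$ over the disc of radius $\rho$ about $z_0$ is $B(z_0)-\rho^2/2$, so the sub-mean inequality gives
$$
\Phi(z_0)=f_j(z_0)\leq B(z_0)+\sigma-\frac{\rho^2}2+\frac{N^3e^{-M}}{\pi\rho^2}.
$$
This contradicts the choice of $z_0$ and proves the claim.

It follows that $D\leq jg+B+C_0M(1+\sqrt j\,y)$ at good points of $H_{r_k}$. The same argument with $f_{-j}$ bounds $-D$. On $H_{r_{k+1}}$ we have $\theta_R\leq Cy/r$, and $M\sqrt K\,y\leq M^2+Ky^2$ everywhere. This proves \eqref{eqn:induction} for $k+1$.

\emph{Step 3.} Up to constants, the ratio $A_k/(Kr)$ is squared at each step. Thus $A_5\leq CKrN^{-0.32}\leq\sqrt K$, and $f_0\leq CM^2$ at good points with $|z|\leq2K^{-1/2}$. By symmetry and the sub-mean inequality, $f_0\leq CM^2$ on the whole disc $|z|\leq K^{-1/2}$. Since $f_0$ vanishes on the real axis, it is at most $CM^2\theta_{K^{-1/2}}$ on the upper half of this disc. The lemma follows.
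\end{proof}

\subsection{Comparison of Flows}

\begin{prop}\label{prop:rigidity}
Fix a finite set $\W$ and a constant $C_1$. Suppose that $a,b\in\Lambda$ are joined by a path of at most $C_1N$ steps, and that $|\mu(b-a;z)|\leq C_1Ky^2$ on $H_r$. For large $N$, with probability at least $1-e^{-M}$,
\begin{equation}\label{eqn:rigid}
\|T(a,b;z)-1\|\leq N^{0.33}|z|\qquad\text{for }|z|\leq N^{-0.33}.
\end{equation}
On this event $|\gamma(b)-\gamma(a)|\leq N^{0.33}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:maximum} with
$$
g=g_{w_0},\qquad f_j(z)=d(a+je_{w_0},b;z),\qquad D=h(b)-h(a).
$$
Clearly $f_j\leq CN^2$. Fix $z\in H_r$. Outside an event of probability $3N^2e^{-3M}$, we have $U\geq e^{-3M}$ at $b$ and at all the points $a+je_{w_0}$ with $|j|\le N^2$. By Lemma \ref{lem:height}(i) and Hoeffding's inequality, the increment of $h$ along a segment of $j$ steps in the direction $e_w$ is within $M\sqrt j\,\ell_w$ of its mean, except with probability $2e^{-M^2/2}$.

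Applying this to the segments between $a$ and $a+je_{w_0}$, and using Lemma \ref{lem:height}(iii), gives \eqref{eqn:hypa}. Applying it to at most $|\W|$ segments which join $a$ to $b$ gives $|D|\leq C_1Ky^2+CM\sqrt N\,y$, and hence \eqref{eqn:hypb}. The total probability of failure is at most $e^{-2M}$. By Fubini's theorem and Markov's inequality, the set $E$ of points $z$ where a failure occurs has area at most $e^{-M}$, with probability at least $1-e^{-M}$.

On this event Lemma \ref{lem:maximum} shows that $\|T(a,b;z)\|\leq C$ for $|z|\leq(M^2\sqrt K)^{-1}$. The Schwarz lemma gives $\|T(a,b;z)-1\|\leq CM^2\sqrt K\,|z|$ on that disc, which implies \eqref{eqn:rigid}. The last assertion follows from \eqref{eqn:sym}.
\end{proof}

\begin{cor}\label{cor:comparison}
Fix $(x,t)\in\R^2$ and parameters such that $w,w^*,v,v^*$ are distinct. In the stationary net with parameters $\eps w,\eps w^*,\eps v,\eps v^*$, let $a=b_{\eps w}(x,t)$ and $b=b_{\eps v}(x,t)$. For every $p\geq1$ and $0<\eps\leq1$, with probability at least $1-C_p\eps^p$,
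$$
\|T(a,b;z)-1\|\leq\eps^{0.01}|z|\qquad\text{for }|z|\leq\eps^{-0.01}.
$$
Moreover, $\|\gamma(b)-\gamma(a)\|_{L^p}\leq C_p\eps^{0.01}$.
\end{cor}

\begin{proof}
We may assume that $\eps$ is small. Divide all labels by $\eps$ and put $N=\eps^{-3}$. This replaces $z$ by $\eps z$, and the two lattice points become $b_w(N^{2/3}x,Nt)$ and $b_v(N^{2/3}x,Nt)$. By \eqref{eqn:mean}, on $H_r$ their difference satisfies
$$
|\mu|\leq C(1+N^{2/3}r^2+Nr^3)y^2\leq CKy^2.
$$
Proposition \ref{prop:rigidity} applies, and $\eps N^{0.33}=\eps^{0.01}$. On the exceptional event we use the trivial bound $|\gamma(b)-\gamma(a)|\leq C\eps^{-2}$.
\end{proof}

\section{The Scaling Limit}\label{sec:limit}

\subsection{Convergence}

By a \emph{Brownian curve} we mean a two-sided isotropic Brownian motion in $\R^3$, based at the origin and with mean square $|x|$ at $x$.

\begin{thm}\label{thm:limit}
There is a continuous random field $\Gamma:\R^2\to\R^3$ such that, for every $\alpha>0$, the discrete filament flow of a polygon in equilibrium satisfies
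\begin{equation}\label{eqn:limit}
N^{-1/3}\Big(\gamma_{\lfloor N^{2/3}x\rfloor}\big(\lfloor Nt/2\alpha\rfloor\big)-\gamma_0(0)\Big)\longrightarrow\Gamma(x,t)\qquad(N\to\infty).
\end{equation}
The convergence holds in law, locally uniformly in $(x,t)$, and all joint moments converge. The field $\Gamma$ has stationary increments and is rotation invariant in law. Each $\Gamma(\cdot,t)-\Gamma(0,t)$ is a Brownian curve, and for $c>0$ the field $c^{-1}\Gamma(c^2x,c^3t)$ has the same law as $\Gamma$.
\end{thm}

\begin{proof}
For admissible $w$ let $\Gamma_w(x,t)=\gamma(b_w(x,t))$. By scaling of nets,
\begin{equation}\label{eqn:scaling}
\Gamma_{\eps w}(x,t)=\eps\,\Gamma_w(\eps^{-2}x,\eps^{-3}t)\qquad\text{in law.}
\end{equation}
Fix finitely many points of $\R^2$, and let $\nu_w$ be the joint law of the values of $\Gamma_w$ at these points. Corollary \ref{cor:comparison} gives
\begin{equation}\label{eqn:wasserstein}
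W_p(\nu_{\eps w},\nu_{\eps v})\leq C(p,w,v)\,\eps^{0.01},
\end{equation}
where $W_p$ is Wasserstein distance. Passing through a third parameter, we see that this holds for all admissible $w$ and $v$.

Take $v=w/2$ and sum a geometric series. This shows that $\nu_{2^{-j}\eps w}$ converges as $j\to\infty$, to a limit within $C(p,w)\eps^{0.01}$ of $\nu_{\eps w}$. By \eqref{eqn:wasserstein}, the limit of $\nu_{2^{-j}v}$ is the same for every admissible $v$. Hence $\nu_{\eps w}$ converges in every $W_p$ as $\eps\to0$, and the limit does not depend on $w$. These limits define the finite-dimensional laws of $\Gamma$.

By \eqref{eqn:staircase} and \eqref{eqn:scaling}, the left side of \eqref{eqn:limit} is within $O(\eps)$ of a copy of $\Gamma_{\eps w}$, where $w=\alpha+i$ and $\eps=N^{-1/3}$. Convergence of moments at $(0,\pm1)$, together with independence of the edges at a fixed time, gives
$$
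\|\gamma_{2m}(s)-\gamma_0(0)\|_{L^p}\leq C_p\big(|m|^{1/2}+|s|^{1/3}\big).
$$
By stationarity and Kolmogorov's criterion, the piecewise linear interpolations of the rescaled fields are tight. This gives locally uniform convergence to a continuous field. Self-similarity follows from \eqref{eqn:scaling}, the Brownian law from Donsker's theorem, and the other invariances from those of the net.
\end{proof}

\subsection{The Limiting Frame}

It remains to rule out a limit which does not move. For this it is convenient to realize $\Gamma$ on a single net. Fix $w=1+i$, let $\eps_j=2^{-j}$, and take the stationary net whose parameters are $\eps_jw$ and $\eps_jw^*$ for all $j\geq0$. Write $b_j=b_{\eps_jw}$.

\begin{lem}\label{lem:frame}
For each $(x,t)$ the limits
$$
\Gamma(x,t)=\lim_j\gamma(b_j(x,t)),\qquad\Psi(x,t;z)=\lim_jT(0,b_j(x,t);z)
$$
exist almost surely, the second locally uniformly in $z\in\C$. They have the following properties.
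\begin{itemize}
\item[(i)] $\Psi$ is entire in $z$, lies in $\mathrm{SU}(2)$ for real $z$, and equals $1+z\Gamma+O(z^2)$.
\item[(ii)] $\Psi(x,0;\cdot)^{-1}\Psi(x,1;\cdot)$ has the same law for every $x$.
\item[(iii)] For fixed $x$, $t$ and $z$, the process $F(x')=\Psi(x,t;z)^{-1}\Psi(x',t;z)$, $x'\geq x$, is a version of the solution of the It\^o equation
$$
dF=F\big(z\,d\Gamma(x',t)-\tfrac12z^2\,dx'\big),\qquad F(x)=1.
$$
\item[(iv)] With positive probability, $\Psi(0,1;\cdot)$ is not identically $1$.
\end{itemize}
\end{lem}

\begin{proof}
Corollary \ref{cor:comparison} and the Borel--Cantelli lemma give the convergence and (i). Part (ii) follows from translation invariance, since rounding changes a lattice point by a bounded number of steps, each of which contributes a factor $1+O(\eps_j)$.

For (iii) we use the following case of \cite[Theorem 5.4]{KuP}. If a random walk with independent, uniformly small matrix increments $\xi_k$ converges to a Brownian motion with drift $Y$, and its mean has uniformly bounded variation on compact intervals, then the products $\prod(1+\xi_k)$ converge jointly with it to the solution of $dF=F\,dY$. Along a staircase the labels are independent, and \eqref{eqn:L} identifies the increments of $Y$ with those of $z\Gamma(x',t)-z^2x'/2$.

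For (iv), fix $z=(1+i)/4$ and abbreviate $b_j=b_j(0,1)$. We always have $d(b_j,b_{j+1};z)\leq C\eps_j^{-3}$, so Corollary \ref{cor:comparison} shows that the expectations of these distances are summable. Thus $d(0,b_j;z)$ converges in $L^1$. Lemma \ref{lem:height}(iii) and the rescaled form of \eqref{eqn:mean} now give
\[
\E\log\|\Psi(0,1;z)\|^2\geq\lim_j|\mu(b_j;z)|=\tfrac{16}3y^2\re z>0.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:nontrivial}
The constant $c_*=\E|\Gamma(0,1)|^2$ is positive.
\end{thm}

\begin{proof}
Suppose that $\Gamma(0,1)=0$ almost surely. By stationarity, $\Gamma(\cdot,1)=\Gamma(\cdot,0)$. The equations in Lemma \ref{lem:frame}(iii) at times $0$ and $1$ then have the same solution, so $\Psi(x,1)=\Psi(0,1)\Psi(x,0)$ for $x\geq0$. Hence the entire functions
$$
P_x=\Psi(x,0)^{-1}\Psi(x,1)=\Psi(x,0)^{-1}P_0\,\Psi(x,0)
$$
are conjugate to $P_0$, and by part (ii) they all have its law.

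Write $P_0(z)=1+\sum_{k\geq1}X_kz^k$. By part (iv) there is a least $k$ such that $X_k$ is not almost surely zero, and $X_k\in\mathfrak{su}(2)=\R^3$ by part (i). The coefficient of $z^{k+1}$ in $P_x$ is
$$
X_{k+1}+2X_k\times\Gamma(x,0).
$$
Its law does not depend on $x$, so the vectors $X_k\times\Gamma(x,0)$ form a tight family. Consequently the cross products of $X_k$ with $\Gamma(x,0)/\sqrt x$ and with $\Gamma(2x,0)/\sqrt x$ tend to zero in probability as $x\to\infty$. These two Gaussian vectors have a fixed joint law and are almost surely linearly independent. It follows that $X_k=0$ almost surely, a contradiction.
\end{proof}

\subsection{A Flow on Brownian Curves}

\begin{thm}\label{thm:deterministic}
The field $\Gamma$ is almost surely a measurable function of $\Gamma(\cdot,0)$. Consequently the maps
$$
\Theta_t:\Gamma(\cdot,0)\mapsto\Gamma(\cdot,t)-\Gamma(0,t)
$$
preserve Wiener measure, and $\Theta_{t+t'}=\Theta_t\circ\Theta_{t'}$ almost everywhere for all $t,t'\in\R$.
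\end{thm}

\begin{proof}
We show that $\Gamma(\cdot,0)$ determines the whole net of Lemma \ref{lem:frame}. For $a\in\Lambda$ put $c_j(x)=a+b_j(x,0)$, and let
$$
\Gamma^a(x)=\lim_j\big(\gamma(c_j(x))-\gamma(a)\big).
$$
This is a Brownian curve, and $\Gamma^0=\Gamma(\cdot,0)$. Fix a parameter $v$ of the net. The limit $Q(x)=\lim_jq_v(c_j(x))$ exists, with $Q(0)=q_v(a)$ and
\begin{equation}\label{eqn:Q}
\vec Q(x)-\vec Q(0)=\Gamma^{a+e_v}(x)-\Gamma^a(x).
\end{equation}
We claim that $Q(x)$ is a function of $\Gamma^a$.

Let $z=-1/v$ and $x'>x$, and write $c=c_j(x)$ and $c'=c_j(x')$. For large $j$ the matrix $T_j=T(c,c';z)$ is defined, and \eqref{eqn:net} gives
$$
(1+zq_v(c))\,T(c+e_v,c'+e_v;z)=T_j\,(1+zq_v(c')).
$$
Let $\phi_j$ and $\phi_j'$ be unit row vectors annihilating the rank one matrices $1+zq_v(c)$ and $1+zq_v(c')$. The identity shows that $\phi_jT_j$ is a multiple of $\phi_j'$, so
$$
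-\log|\phi_jT_j|^2=\log|\phi_j'T_j^{-1}|^2.
$$
The label $q_v(c')$ is independent of the staircase from $c$ to $c'$. By Lemma \ref{lem:step}, the right side is a sum of independent variables, with mean $\frac43y^2(x'-x)+o(1)$ and variance at most $C(x'-x)+o(1)$ as $j\to\infty$.

By Lemma \ref{lem:frame}(iii), $T_j$ converges to a matrix $F(x')\in\mathrm{SL}(2,\C)$ which is a function of $\Gamma^a$. If $\phi$ is a unit row vector annihilating $1+zQ(x)$, we conclude that $|\phi F(x')|\to0$ in probability as $x'\to\infty$. The line of $\phi$ is therefore the limit in probability of the most contracted line of $F(x')$. It determines $Q(x)$, and the claim is proved.

By \eqref{eqn:Q}, both $\Gamma^{a+e_v}$ and $\gamma(a+e_v)-\gamma(a)$ are functions of $\Gamma^a$. The same holds with $-e_v$ in place of $e_v$. Indeed, the labels $\overline{q_v(-a-e_v)}$ form a stationary net with vertex map $a\mapsto\gamma(-a)$, and we can apply the argument to it. By induction every $\gamma(a)$ is a function of $\Gamma^0$, and hence so is $\Gamma$. The statements about $\Theta_t$ follow from stationarity of increments.
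\end{proof}

\subsection{Spin Transport and Closed Polygons}

The flow commutes with shifts by two vertices, so we group the edges in pairs. Let $\Sigma_m=S_{2m}+S_{2m+1}$, and define the \emph{spin correlation function} $\mathcal C(m,s)=\E\langle\Sigma_m(s),\Sigma_0(0)\rangle$.

\begin{cor}\label{cor:transport}
As $s\to\infty$,
$$
\sum_m|m|\,\mathcal C(m,s)=\E|\gamma_0(s)-\gamma_0(0)|^2\sim c_*(2\alpha s)^{2/3}.
$$
For every smooth compactly supported function $\chi$,
$$
\sum_m\mathcal C(m,s)\,\chi\Big(\frac{2m}{(2\alpha s)^{2/3}}\Big)\longrightarrow\int_\R\chi''(x)\,\E|\Gamma(x,1)|^2\,dx.
$$
\end{cor}

\begin{proof}
Let $\mathcal V(m)=\E|\gamma_{2m}(s)-\gamma_0(0)|^2$. Polarization and stationarity give
$$
2\,\mathcal C(m,s)=\mathcal V(m+1)-2\mathcal V(m)+\mathcal V(m-1).
$$
For $|m|\geq s$ the two vertices are joined by an increasing path of $2|m|$ steps, so $\mathcal V(m)=2|m|$. Both statements now follow by summation by parts from Theorems \ref{thm:limit} and \ref{thm:nontrivial}.
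\end{proof}

The flow also acts on closed equilateral polygons with an even number of edges. We give these the law of independent uniform edges conditioned on closure, which projects to normalized symplectic volume on the Kapovich--Millson space \cite{CS}.

\begin{cor}
The convergence in law \eqref{eqn:limit} holds for random closed polygons with $n(N)$ edges, provided that $n(N)$ is even and $n(N)/N\to\infty$.
\end{cor}

\begin{proof}
On a compact set of $(x,t)$, the left side of \eqref{eqn:limit} depends on $k=O(N)$ consecutive initial edges. Let $p_n$ be the density of a sum of $n$ independent uniform unit vectors. The law of these $k$ edges has density $p_{n-k}(-S_1-\dots-S_k)/p_n(0)$ with respect to product measure. By the local central limit theorem this density tends to $1$ in probability, and hence in $L^1$.
\end{proof}

\section{The Continuous-Time Flow}\label{sec:continuous}

\subsection{Hamiltonian Structure}

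Up to the normalization of time, the Hamiltonian $-\sum\log(1+\langle S_{n-1},S_n\rangle)$ generates the flow
\begin{equation}\label{eqn:ishimori}
\dot\gamma_n=u_n,\qquad u_n=\frac{S_{n-1}\times S_n}{1+\langle S_{n-1},S_n\rangle}.
\end{equation}
Its edges form the Ishimori chain, also called the integrable lattice Landau--Lifshitz model \cite{Ish,FT}. Put
$$
v_n=\frac{S_{n-1}+S_n}{1+\langle S_{n-1},S_n\rangle},\qquad\lambda_n=|v_n|\geq|u_n|.
$$
In equilibrium $\lambda_n^{-2}$ is uniform on $[0,1]$, so $\PP(\lambda_n>R)=R^{-2}$ for $R\geq1$.

\begin{definition}
An \emph{equilibrium solution} is a random family of polygons $\gamma_n(t)$, $t\in\R$, which solves \eqref{eqn:ishimori} in integral form and is in equilibrium at each time.
\end{definition}

Such solutions exist. The chain with periodic edges preserves product measure by Liouville's theorem, and conservation of energy keeps the denominators in \eqref{eqn:ishimori} positive. The velocities are bounded in $L^{3/2}$, uniformly in the period. The laws are therefore tight as the period tends to infinity, and by uniform integrability every limit point is an equilibrium solution. We will not need uniqueness.

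\subsection{Universality of the Limit}

\begin{thm}\label{thm:ishimori}
For every equilibrium solution of \eqref{eqn:ishimori}, the finite-dimensional distributions of
$$
N^{-1/3}\big(\gamma_{\lfloor N^{2/3}x\rfloor}(Nt)-\gamma_0(0)\big)
$$
converge to those of $\Gamma(x,t)$.
\end{thm}

\begin{proof}
Normalize $\gamma_0(0)=0$, and let $w=1+i$. Couple the solution to a stationary net with parameters $w_0=i$, $w$ and $w^*$, so that the polygon at time $0$ is the line $\Z e_{w_0}$. Fix $(x,t)$. We compare the lattice point $a=b_w(N^{2/3}x,Nt)$ with the space-time point $b=(\lfloor N^{2/3}x\rfloor,Nt)$. By the proof of Theorem \ref{thm:limit}, it suffices to show that $|\gamma(b)-\gamma(a)|\leq N^{0.33}$ with probability tending to $1$. We do this by extending the proof of Proposition \ref{prop:rigidity}.

\emph{The frame.} Let
$$
L_n=L(S_n;z),\qquad V_n=\frac{zu_n+z^2v_n}{1+z^2},\qquad|z|<1.
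$$
The quaternionic identities
$$
S_nu_{n+1}=S_n-v_{n+1},\quad u_nS_n=S_n-v_n,\quad S_nv_{n+1}=u_{n+1}-1,\quad v_nS_n=u_n-1
$$
give the Lax equation $\dot L_n=L_nV_{n+1}-V_nL_n$. We can therefore extend $T$ to the space-time points $(n,s)$ by solving $\dot T=TV_n$ in time. The extension is holomorphic in $z$, has determinant $1$, is unitary for real $z$, and satisfies \eqref{eqn:sym}.

For $|z|\leq1/2$, the distance $d$ between $(n,0)$ and $(n,s)$ is at most $C|\int_0^s\lambda_n|$. By Markov's inequality, with probability tending to $1$ all the functions $f_j=d(a+je_{w_0},b;\cdot)$ with $|j|\leq N^2$ are bounded by $N^3$. These integrals are also bounded in $L^{3/2}$ uniformly in $n$. By the Borel--Cantelli lemma they are almost surely $o(|n|)$, locally uniformly in $s$. The parallel fields $\psi^\pm$ thus decay along the polygon at every time, and Lemma \ref{lem:height} extends to the points $(n,s)$, with part (i) applying to segments at a fixed time. As before, this gives \eqref{eqn:hypa}. It remains to check \eqref{eqn:hypb}.

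\emph{The current.} Fix $z\in H_r$, and let $\phi_n$ be a unit row vector along $\psi^-(n,s)$. Then
$$
J_n:=\partial_sh(n,s)=2\re\big(\phi_nV_n\overline\phi_n^{\,\mathsf T}\big),\qquad|J_n|\leq Cy\lambda_n.
$$
At a fixed time, $(J_n,\lambda_n)$ is an $\mathrm{SU}(2)$-invariant function of $S_{n-1}$, $S_n$ and the line of $\phi_{n-1}$. That line depends only on the edges $S_m$ with $m\leq n-2$. Hence $(J_n,\lambda_n)$ is independent of these edges, and the pairs with $n$ of a given parity are independent and identically distributed.

To compute $\kappa=\E J_n$, first average over $S_n$. This replaces $u_n$ by $0$ and $v_n$ by $S_{n-1}$. Now $L_{n-1}=\exp(\vartheta S_{n-1})$ with $\vartheta=\arctan z$, and Lemma \ref{lem:step} says that
$$
\E\log|\phi\exp(\vartheta S)|^2=G(2\im\vartheta)
$$
for a fixed unit row vector $\phi$. Differentiating in $\vartheta$ in the direction $z^2/(1+z^2)$ gives
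\begin{equation}\label{eqn:kappa}
\kappa=2G'(2\im\vartheta)\,\im\frac{z^2}{1+z^2}=\tfrac{16}3y^2\re z+O(|z|^3y^2).
\end{equation}

\emph{Averaging in space.} Write $\operatorname{avg}$ for the average over $1\leq n\leq N$. Hoeffding's inequality at the times $0$ and $Nt$ shows that, except with probability $e^{-3M}$,
\begin{equation}\label{eqn:average}
h(b)-h(0,0)=\lfloor N^{2/3}x\rfloor g_{w_0}+\int_0^{Nt}\operatorname{avg}J_n\,ds+O(M\sqrt N\,y).
\end{equation}
Let $J_n'=J_n\mathbf 1\{\lambda_n\leq\sqrt N\}$. These variables are bounded by $Cy\sqrt N$, have variance at most $Cy^2\log N$, and have mean $\kappa+O(y/\sqrt N)$. Bernstein's inequality, applied to each parity, shows that at a fixed time
$$
|\operatorname{avg}J_n'-\kappa|\leq CMy/\sqrt N
$$
except with probability $e^{-5M}$. By Markov's inequality, outside an event of probability $e^{-3M}$ the times between $0$ and $Nt$ at which this fails have measure at most $1$. On the complement of that event,
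$$
\int_0^{Nt}\operatorname{avg}J_n'\,ds=Nt\kappa+O(M\sqrt N\,y).
$$
The rest of the integral in \eqref{eqn:average} is bounded by $CyY$, where
$$
Y=\left|\int_0^{Nt}\operatorname{avg}\big(\lambda_n\mathbf 1\{\lambda_n>\sqrt N\}\big)\,ds\right|.
$$
The variable $Y$ does not depend on $z$, and $\E Y\leq C\sqrt N$. Hence $Y\leq A$ with probability tending to $1$.

On this event, \eqref{eqn:even}, \eqref{eqn:kappa} and \eqref{eqn:average} give
$$
h(b)-h(0,0)=\tfrac43y^2\big(N^{2/3}x+4Nt\re z\big)+O(Ay+Ky^2),
$$
apart from an event of probability $2e^{-3M}$ for each $z$. By \eqref{eqn:mean} and Hoeffding's inequality, $h(a)-h(0,0)$ satisfies the same estimate. Thus \eqref{eqn:hypb} holds for $D=h(b)-h(a)$. By Fubini's theorem, with probability tending to $1$ the exceptional set of $z$ has area at most $e^{-M}$. Lemma \ref{lem:maximum} and the Schwarz lemma now give \eqref{eqn:rigid}, and the proof is complete.
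\end{proof}

\end{document}
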